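\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bK{\mathbb{K}}
\def\bP{\mathbb{P}}
\def\bT{\mathbb{T}}
\def\t{\mathfrak{t}}
\def\m{\mathfrak{m}}
\def\h{\hbar}
\def\H{{\mathcal H}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}

\title[Quantum cohomology of group compactifications]{The quantum cohomology of compactifications of reductive groups and the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an equivariant mirror theorem for every smooth projective toroidal
compactification of a connected reductive group. The mirror series is built
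from the product of two eigenfunctions of the quantum Toda lattice and one
hypergeometric factor for each boundary divisor. It is identified by a
uniqueness argument which rests on the flatness of the Dubrovin connection
and on the degree two relation in the quantum cohomology of $G/B$. We deduce
a closed formula for the quantum period of all Fano compactifications of this
kind, and a presentation of the localized equivariant quantum cohomology ring
of the wonderful compactification in every Lie type.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive complex algebraic group, $T\subset G$ a
maximal torus with Lie algebra $\t$, and $W$ the Weyl group. We fix a set
$\Phi^+$ of positive roots, with simple roots $\alpha_1,\ldots,\alpha_l$.
The simple coroots $\alpha_i^\vee\in\t$ generate a lattice $Q^\vee$ and a
monoid $Q^\vee_+$, and $\hgt(\sum n_i\alpha_i^\vee)=\sum n_i$. We also fix a
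$W$-invariant symmetric form $(\ ,\ )$ on $\t$ which is positive definite on
the cocharacters.

By a {\it regular compactification} of $G$ we mean a smooth projective
toroidal $G\times G$-variety $X$ with open orbit $G$. If $G=T$, these are the
projective toric manifolds. If $G$ is adjoint, the smallest one is the
{\it wonderful compactification} of De Concini and Procesi [DC-Pr], which for
$G=PGL_n$ is the variety of complete collineations. We will use the following
facts (see [Bri, section 3.1 and the appendix] and [Br-Ku, chapter 6]).

\begin{itemize}
\item $X$ is given by a smooth fan $\Sigma$ which subdivides the dominant
chamber. The closure $\overline T\subset X$ is the toric manifold of the fan
$W\Sigma$.
\item The rays $\rho$ of $\Sigma$, with primitive generators $v_\rho$, label
the boundary divisors $D_\rho$. These span $H^2(X,\bQ)$.
\item A maximal cone $\sigma\in\Sigma$ gives a torus fixed point
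$z_\sigma\in\overline T$. Its orbit $Y_\sigma$ is a product of two flag
manifolds of $G$, and it is the transversal intersection of the $D_\rho$ with
$\rho\in\sigma$.
\item Let $\bT=T\times T$ act by $g\mapsto t_1gt_2$, and let $(a,b)$ be the
generic point of $\t\times\t$. The fixed points are the points
$p=uz_\sigma w^{-1}$, $u,w\in W$. Put $a_p=u^{-1}a$ and $b_p=w^{-1}b$. The
weights of $T_pY_\sigma$ are $\alpha(a_p)$ and $\alpha(b_p)$,
$\alpha\in\Phi^+$. The normal weights are the restrictions $D_\rho|_p$,
$\rho\in\sigma$, of the equivariant classes of the boundary divisors. They are
determined by
\begin{equation}\label{weights}
\sum_\rho D_\rho|_p\,v_\rho=a_p+b_p,\qquad D_\rho|_p=0\ \text{ for }\rho\notin\sigma .
\end{equation}
\end{itemize}
We identify a curve class $d$ with the vector of the numbers
$d_\rho=D_\rho\cdot d$, and we set $\gamma(d)=\sum_\rho d_\rho v_\rho$.
Adding up the weights gives
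\begin{equation}\label{c1}
c_1(X)\cdot d=\sum_\rho d_\rho+2\hgt\gamma(d).
\end{equation}

The quantum cohomology of toric manifolds was computed by Givental [Gi2], and
that of flag manifolds by Kim [Kim]. The goal of this paper is to solve the
same problem for the varieties $X$, which combine the two geometries.

We first recall the Dubrovin connection. Let $Z$ be a projective manifold on
which $\bT$ acts with finitely many fixed points. Put $\bK=\bC(\t\times\t)$ and
$\H=H^*_\bT(Z)\otimes\bK$, so that $\H$ is the algebra of $\bK$-valued
functions on $Z^\bT$. Let $\Lambda$ be the Novikov ring over $\bK$, with
monomials $q^d$ and maximal ideal $\m$. For $Z=X$ we allow as exponents all
integral vectors $d$ in the Mori cone with $\gamma(d)\in Q^\vee$. Tensor
products with $\Lambda$ and $\m$ are completed. For $\tau,\phi\in\H$ set
$$
S_\tau(\phi)=\phi+\sum_{(d,n)\ne(0,0)}\frac{q^d}{n!}\,(\ev_0)_*\left(
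\frac{\ev_1^*\phi\,\prod_{i=2}^{n+1}\ev_i^*\tau}{\h-\psi_0}
\cap[\overline M_{0,n+2}(Z,d)]^{\rm vir}\right),
$$
and extend this linearly in $\phi$ over $\Lambda$ and $\bK[\h]$. The operator
$S_\tau$ is a fundamental solution of the flat Dubrovin connection [Gi1]. In
particular, if $\tau$ and $\phi$ do not depend on $q$, then
\begin{equation}\label{flat}
(\h\theta_D+D)\,S_\tau(\phi)=S_\tau(D\circ_\tau\phi)
\end{equation}
for every equivariant divisor class $D$. Here $\circ_\tau$ is the quantum
product and $\theta_Dq^d=(D\cdot d)q^d$. We have
$S_\tau(1)=1+\tau/\h+O(\h^{-2})$. The series $J=S_0(1)$ is the
{\it $J$-function} of $Z$, and $\circ=\circ_0$ is the small quantum product.

Define rational functions $A_\gamma(a)$ of $a$ and $\h$, for
$\gamma\in Q^\vee$, by $A_0=1$, $A_\gamma=0$ for $\gamma\notin Q^\vee_+$, and
\begin{equation}\label{toda}
\big(2\h(a,\gamma)+\h^2(\gamma,\gamma)\big)A_\gamma(a)=
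\sum_{i=1}^l(\alpha_i^\vee,\alpha_i^\vee)\,A_{\gamma-\alpha_i^\vee}(a).
\end{equation}
They are the coefficients of an eigenfunction of the quantum Toda lattice. The
next lemma is due to Givental and Kim (see [Kim]).

\begin{lemma}\label{flag}
Let $p$ be a fixed point of the flag manifold of $G$, with tangent weights
$\alpha(a_p)$, $\alpha\in\Phi^+$. The $J$-function of the flag manifold
restricts at $p$ to $\sum_\gamma A_\gamma(a_p)q^\gamma$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be the divisor class whose restriction to each fixed point $p$
is the value at $a_p$ of the $i$-th fundamental weight. One has
$\lambda_i\circ\lambda_j=\lambda_i\lambda_j+\delta_{ij}q^{\alpha_i^\vee}$
(see [Kim], [Ma]); for degree reasons, the quantum correction is the same as
in the non-equivariant theory. If $a'$ is the projection of $a$ to the span
of the coroots, we obtain the degree two relation
\begin{equation}\label{two}
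\sum_{i,j}(\alpha_i^\vee,\alpha_j^\vee)\,\lambda_i\circ\lambda_j
=(a',a')+\sum_i(\alpha_i^\vee,\alpha_i^\vee)\,q^{\alpha_i^\vee}.
\end{equation}
Apply $S_0$, use (\ref{flat}) twice, and restrict to $p$. The coefficient of
$q^\gamma$ in the resulting equation is (\ref{toda}).
\end{proof}

We return to $X$. Put
$$
B_\gamma(a,b)=\sum_{\gamma'+\gamma''=\gamma}A_{\gamma'}(a)A_{\gamma''}(b),
\qquad
\{c\}_n=\begin{cases}\prod_{j=1}^n(c+j\h)^{-1}, & n\ge0,\\[2pt]
\prod_{j=n+1}^0(c+j\h), & n<0.\end{cases}
$$
Note that $\{0\}_n=0$ for $n<0$. We define an $\H$-valued series $I$ by its
restrictions to the fixed points:
\begin{equation}\label{I}
I_p=\sum_{d}q^d\,B_{\gamma(d)}(a_p,b_p)\prod_\rho\{D_\rho|_p\}_{d_\rho}.
\end{equation}
The sum is over all integral vectors $d=(d_\rho)$ with $\gamma(d)\in Q^\vee$.
We will see that only vectors in the Mori cone contribute. Our main result is
the following.

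\begin{theorem}\label{main}
Let $X$ be a regular compactification of a connected reductive group.
\begin{itemize}
\item[(a)] There are unique $\tau\in\H\otimes\m$ and
$\phi\in1+\H[\h]\otimes\m$ such that $I=S_\tau(\phi)$.
\item[(b)] If $-K_X$ is nef, then $\phi=1$, and $\tau$ is the coefficient of
$\h^{-1}$ in the expansion of $I$ at $\h=\infty$.
\item[(c)] If $X$ is Fano, then $I$ is the $J$-function of $X$.
\end{itemize}
\end{theorem}

Part (a) says that $I$ gives a point of Givental's Lagrangian cone. Part (c)
applies to all wonderful compactifications, since these are Fano. The theorem
is proved in section 2. We now derive two consequences.

\begin{corollary}\label{chev}
If $X$ is Fano, then the matrix $S_0$ and the operators $D_\rho\circ$ are
obtained from (\ref{I}) by differentiation and one Birkhoff factorization.
These operators generate the ring $(\H\otimes\Lambda,\circ)$.
\end{corollary}

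\begin{proof}
By (\ref{weights}), the classes $D_\rho$ separate the fixed points. So they
generate $\H$, and by Nakayama's lemma they generate the quantum ring. Write
the idempotent of $\H$ supported at $p$ as a polynomial $P_p(\{D_\rho\})$. Let
$M$ be the matrix with columns $P_p(\{\h\theta_{D_\rho}+D_\rho\})I$. By
(\ref{flat}) we have $M=S_0U$, where $U\equiv{\rm Id}$ modulo $\m$ and the
coefficients of $U$ are polynomial in $\h$. Since $S_0={\rm Id}+O(\h^{-1})$,
this equation determines both factors, one degree at a time. Then
(\ref{flat}) gives $D_\rho\circ$.
\end{proof}

The {\it quantum period} of a Fano manifold is the $H^0$-component of its
non-equivariant $J$-function at $\h=1$.

\begin{corollary}\label{period}
If $X$ is Fano, then its quantum period is
$$
\sum_{d_\rho\ge0,\ \gamma(d)\in Q^\vee_+}q^d\,
\frac{B_{\gamma(d)}(0,0)|_{\h=1}}{\prod_\rho d_\rho!}.
$$
\end{corollary}

\begin{proof}
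The $H^0$-component of the non-equivariant limit of a class is obtained by
restricting it to any fixed point and setting $a=b=0$. Do this in (\ref{I}).
\end{proof}

For $G=PGL_2$ the formula gives $\sum q^k/(k!)^4$, the quantum period of
$\bP^3$. For complete collineations of $\bC^3$, the class of a general line in
$\bP^8$ has $d=(3,0)$ and $B_{\gamma(d)}(0,0)|_{\h=1}=6$, so its coefficient
is $1$, as it is for $\bP^8$.

In section 3 we use Theorem \ref{main} to give generators and relations for
the quantum ring of the wonderful compactification. The relations are the
conservation laws of two coupled Toda lattices.

\medskip
{\bf Remarks.} 1. For $G=T$, Theorem \ref{main} is the toric mirror theorem of
Givental [Gi2] and Brown [Bro]. For non-abelian $G$, the classical cohomology
is described in [Bi-DC-Pr], [Bri] and [Str], and mirror symmetry was a
motivation for the toric degenerations of Alexeev and Brion [Al-Br].
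Individual Gromov--Witten invariants can be computed as sums over graphs
[Liu-Sh], and Iritani's theorem [Ir] applies to those $X$ which are given as
iterated blow-ups. As far as we know, no closed formula for the $J$-function
and no presentation of the quantum ring were available, except in small cases
such as $\bP^3$ and the three-dimensional quadric. Related recent work treats
horospherical varieties of Picard number one [Go-Pe-Pe-Sa], Schubert varieties
[Li-Ri-Ya], and Hamiltonian GKM spaces [Ho].

2. The plan of the proof comes from Mare [Ma], who shows that flatness and the
degree two relation characterize the quantum product of $G/B$ and then checks
these properties for an explicit candidate (see also [Am-Gu]). We use
flatness to characterize the solutions of the Dubrovin connection of $X$
(Proposition \ref{unique}). This is a variant of the characterizations of
Givental [Gi1], [Gi3] and Brown [Bro]. The degree two relation is used on the
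closed orbits. The main new step is to show that it also governs the
invariant curves which leave a closed orbit and return to it (Proposition
\ref{reflection}). The shape of (\ref{I}) is that of an archimedean
Rankin--Selberg integral, cf.\ [Sta].

3. Corollary \ref{period} produces Laurent polynomial mirrors. Let $f(x;y)$ be
a Laurent polynomial in $x$, polynomial in $y_1,\ldots,y_l$, such that the
constant term of $e^f$ in $x$ is $\sum A_\gamma(0)|_{\h=1}y^\gamma$. (Mirrors
of flag manifolds are constructed in [Gi4] and [Ri].) Let $t$ run over the
torus dual to $T$, and put $y_i=t^{-\alpha_i^\vee}$. Then the quantum period
of a Fano $X$ is the constant term in $(x,x',t)$ of the exponential of
$$f(x;y)+f(x';y)+\sum_\rho q_\rho t^{v_\rho}.$$

4. We do not treat the other complete symmetric varieties, such as complete
quadrics. These may have fixed points outside the closed orbit.

\section{Flatness and the poles of the mirror series}

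In this section we prove Theorem \ref{main}.

Let $Z$ be as in the introduction. We assume that the tangent weights at each
fixed point are pairwise non-proportional, and that the equivariant divisor
classes separate the fixed points. Both assumptions hold for $X$ and for flag
manifolds.

Each tangent weight $\chi$ at a fixed point $p$ belongs to a unique invariant
curve $C\simeq\bP^1$, which contains one more fixed point $p'$. The normal
bundle of $C$ is a sum of equivariant line bundles, with degrees $n_j$ and
with weights $w_j$ at $p$ and $w_j-n_j\chi$ at $p'$. For $k\ge1$ we set
\begin{equation}\label{R}
R(p,C,k)=\Res_{\h=-\chi/k}\Big(\{\chi\}_k\{0\}_k\prod_j\{w_j\}_{kn_j}\Big).
\end{equation}
At $\h=-\chi/k$, the last product is the Euler class of the normal space at
$p$ divided by the Euler class of $H^0-H^1$ of the normal bundle, pulled back
to the $k$-fold cover of $C$. So it depends only on the equivariant $K$-class
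of the normal bundle. We may therefore compute it from any matching
$w\mapsto w-n\chi$ of the normal weights at $p$ with those at $p'$.

Consider series $f=(f_p)_{p\in Z^\bT}$ of the form
$f_p=1+\sum_{d\ne0}q^df_{p,d}$, with $f_{p,d}\in\bK(\h)$. We are interested in
two conditions.
\begin{itemize}
\item[(A)] Apart from $0$ and $\infty$, the functions $f_{p,d}$ have at most
simple poles, located at the points $\h=-\chi/k$, and
$$\Res_{\h=-\chi/k}f_p=q^{k[C]}\,R(p,C,k)\,f_{p'}|_{\h=-\chi/k}.$$
\item[(B)] All coefficients of $\h\log f_p$ are regular at $\h=0$.
\end{itemize}

\begin{lemma}\label{AB}
If $\tau\in\H\otimes\m$ and $\phi\in1+\H[\h]\otimes\m$, then $S_\tau(\phi)$
satisfies (A) and (B).
\end{lemma}

\begin{proof}
Condition (A) is Givental's recursion [Gi1], [Gi3], obtained by virtual
localization [Gr-Pa]. If the marked point $0$ lies on a contracted component,
then $\psi_0$ is nilpotent and the only pole is at $\h=0$. If it lies on a
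$k$-fold cover of $C$, then $\psi_0=-\chi/k$. The cover contributes
$q^{k[C]}R(p,C,k)/(\h+\chi/k)$, and the rest of the curve contributes the
value of the series at $p'$ for $\h=-\chi/k$.

We deduce (B) from flatness. Regard $\tau$ for the moment as a formal point of
$\H$, independent of $q$. Let $e_{p'}\in\H$ be the idempotent supported at
$p'$. Fix $p$, and set
$$h=S_\tau(e_p)|_p,\qquad r(\cdot)=h^{-1}S_\tau(\cdot)|_p.$$
At $q=0$ we have $h=e^{\tau|_p/\h}$, the form $r$ is evaluation at $p$, and
$D\circ_\tau$ is the cup product with $D$. Equation (\ref{flat}) becomes
\begin{equation}\label{riccati}
\begin{aligned}
\h\theta_D\log h&=r(D\circ_\tau e_p)-D|_p,\\
\h\theta_D\,r(e_{p'})&=r(D\circ_\tau e_{p'})-r(D\circ_\tau e_p)\,r(e_{p'}).
\end{aligned}
\end{equation}
Let $r_d$ be the coefficient of $q^d$ in $r$, where $d\ne0$. We have
$r_d(e_p)=0$. For $p'\ne p$, the second equation expresses
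$$\big((D\cdot d)\h+D|_p-D|_{p'}\big)\,r_d(e_{p'})$$
as a polynomial over $\bK[[\tau]]$ in the values of the forms $r_{d'}$ of
lower degree. Choose $D$ with $D|_p\ne D|_{p'}$. By induction, all $r_d$ are
regular at $\h=0$. The first equation, with $D$ ample, now shows that
$\h\log h$ is regular at $\h=0$. Finally, substitute the given $\tau$. Then
$S_\tau(\phi)|_p=h\,r(\phi)$, where $r(\phi)$ is regular at $\h=0$ and is
congruent to $1$ modulo $\m$.
\end{proof}

\begin{proposition}\label{unique}
If $f$ satisfies (A) and (B), then $f=S_\tau(\phi)$ for unique
$\tau\in\H\otimes\m$ and $\phi\in1+\H[\h]\otimes\m$. If moreover
$f=1+O(\h^{-1})$ at $\h=\infty$, then $\phi=1$ and $\tau$ is the coefficient
of $\h^{-1}$ in $f$.
\end{proposition}

\begin{proof}
We argue by induction on the degree with respect to an ample class. Suppose
that $g=S_\tau(\phi)$ agrees with $f$ in all degrees smaller than that of $d$.
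Both series satisfy (A), so $f_{p,d}-g_{p,d}$ has no poles other than $0$ and
$\infty$. This difference is also the coefficient of $q^d$ in
$\log f_p-\log g_p$. By (B), its pole at $0$ is at most simple. Hence
$$f_d-g_d=\tau_d/\h+\phi_d,\qquad \tau_d\in\H,\quad\phi_d\in\H[\h].$$
Adding $\tau_dq^d$ to $\tau$ and $\phi_dq^d$ to $\phi$ changes $g$ by
$(\tau_d/\h+\phi_d)q^d$ plus terms of higher degree. This proves existence and
uniqueness. If $f=1+O(\h^{-1})$, then each $\phi_d$ vanishes in turn, because
$S_\tau(1)=1+\tau/\h+O(\h^{-2})$.
\end{proof}

It remains to check (A) and (B) for the series $I$. For (B) we use an
elementary form of an argument from [Co-Gi] and [Co-Co-Ir-Ts]. The second
assertion of the lemma will be needed in section 3. For a series
$u=\sum u_dq^d$, we write $\nabla u=\sum u_d\,d\,q^d$.

\begin{lemma}\label{gamma}
Let $f=1+\sum_{d\ne0}f_dq^d$ be a scalar series which satisfies (B). Let
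$c\in\bK$ be nonzero, and let $\ell$ be a linear form which is integral on the
exponents. Then $\tilde f=\sum f_d\{c\}_{\ell(d)}q^d$ satisfies (B). If $u$
and $\tilde u$ are the values at $\h=0$ of $\h\log f$ and $\h\log\tilde f$,
then
$$
\nabla\tilde u(q)=\nabla u(y),\qquad\text{where}\quad
y^d=q^d\big(c+\ell(\nabla\tilde u(q))\big)^{-\ell(d)}.
$$
\end{lemma}

\begin{proof}
Let $s_m$ be the polynomial with $s_m(0)=0$ and $s_m(n)-s_m(n-1)=n^m$. Put
$$
g(\xi,\h)=\sum_{m\ge1}\frac{(-1)^{m-1}}{mc^m}\,\h^{m+1}s_m(\xi/\h)
\ \in\ \xi\,\bK[[\xi,\h]].
$$
Then $\{c\}_n=c^{-n}\exp(-g(n\h,\h)/\h)$ for all $n\in\bZ$, and
$\partial_\xi g(\xi,0)=\log(1+\xi/c)$. Define
$$
f^s=\sum_df_d\,c^{-\ell(d)}\exp\big(-s\,g(\ell(d)\h,\h)/\h\big)\,q^d,
\qquad F^s=\h\log f^s.
$$
The series $F^0$ is regular at $\h=0$, and $f^1=\tilde f$. If
$\theta q^d=\ell(d)q^d$, then
$$
\partial_sF^s=-(f^s)^{-1}g(\h\theta,\h)f^s=-g(\h\theta+\theta F^s,\h)\cdot1 .
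$$
The coefficient of $q^d$ in this equation has the form
$\partial_sF^s_d=-\kappa F^s_d+N$. Here
$\kappa=g(\ell(d)\h,\h)/\h\in\h\bK[[\h]]$, and $N$ involves only coefficients
of $F^s$ of lower degree. If those are regular, then $N$ is an
$\h$-adically convergent sum of regular terms, since the factor $\theta F^s$
can occur only a bounded number of times in degree $d$. Solving this linear
equation shows that $F^s_d$ is regular. So (B) follows by induction.

At $\h=0$ we obtain $\partial_su^s=-g(\theta u^s,0)$, where
$u^s=F^s|_{\h=0}$. Thus $\eta^s=\nabla u^s$ satisfies
$$\partial_s\eta^s=-\log\big(1+\ell(\eta^s)/c\big)\,\theta\eta^s .$$
Hence $\eta^s$ is constant along the characteristics
$q(s)^d=q^d(1+\ell(\eta^0(q))/c)^{s\ell(d)}$. Taking $s=1$, and including the
rescaling by $c^{-\ell(d)}$, gives the second assertion.
\end{proof}

For (A) we need an identity for the product of two Toda eigenfunctions. In
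rank one it goes back to Lommel's results on products of Bessel functions
(see [Wa]).

\begin{proposition}\label{reflection}
Let $\alpha$ be a simple root, $s$ its reflection, and $n\ge1$. On the
hyperplane $\alpha(a+b)+n\h=0$ we have
$$
B_\gamma(a,b)=\{\alpha(a)\}_n\{\alpha(b)\}_n\,B_{\gamma-n\alpha^\vee}(sa,sb)
$$
for all $\gamma\in Q^\vee$ with $\alpha(\gamma)\ge n$.
\end{proposition}

\begin{proof}
Both sides are homogeneous of the same degree, so we may set $\h=1$. We take
for $(a,b)$ a very general complex point of the hyperplane. Then each of $a$
and $b$ is very general in $\t$.

We work with formal sums of symbols $e^\mu$, $\mu\in\t$, and call
$\alpha(\mu)$ the {\it level} of $e^\mu$. Define operators by
$\vartheta e^\mu=\alpha(\mu)e^\mu$ and $\Delta e^\mu=(\mu,\mu)e^\mu$. By
(\ref{toda}), the series $\Psi_a=\sum_\gamma A_\gamma(a)e^{a+\gamma}$ is the
unique solution of
\begin{equation}\label{eigen}
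\Big(\Delta-\sum_i(\alpha_i^\vee,\alpha_i^\vee)e^{\alpha_i^\vee}-(a,a)\Big)\Psi=0
\end{equation}
with exponents in $a+Q^\vee_+$ and leading term $e^a$.

{\it Step 1: rank one.} Put $t=e^{\alpha^\vee}$, which has level $2$, and
$$E_\nu=\sum_{k\ge0}\frac{t^{k+\nu/2}}{k!\,\Gamma(k+\nu+1)}.$$
Comparing coefficients gives
\begin{equation}\label{bessel}
(\vartheta^2-4t-\nu^2)E_\nu=0,\qquad
\vartheta E_\nu=t^{1/2}(E_{\nu-1}+E_{\nu+1}).
\end{equation}
Suppose that $\nu+\nu'=m$ is an integer. By Vandermonde's identity, the
coefficient of $t^{j/2}$ in $E_\nu E_{\nu'}$, for $j\ge0$ and $j\equiv m$
modulo $2$, is
$$
\binom{j}{(j-m)/2}\,\Gamma\Big(1+\frac{j+\nu-\nu'}2\Big)^{-1}
\Gamma\Big(1+\frac{j-\nu+\nu'}2\Big)^{-1}.
$$
This does not change when $(\nu,\nu')$ is replaced by $(-\nu,-\nu')$. Hence
all terms of $E_\nu E_{\nu'}-E_{-\nu}E_{-\nu'}$ have level at most $-1$. By the
second formula in (\ref{bessel}), for $i,i'\in\{0,1\}$ all terms of
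\begin{equation}\label{lommel}
\vartheta^iE_\nu\cdot\vartheta^{i'}E_{\nu'}-
\vartheta^iE_{-\nu}\cdot\vartheta^{i'}E_{-\nu'}
\end{equation}
have level at most $i+i'-1$.

{\it Step 2: reduction to rank one.} Write
$\mu=\mu_\perp+\frac12\alpha(\mu)\alpha^\vee$ for $\mu\in\t$, and put
$\nu=\alpha(a)$. Let $\eta$ run over the monoid generated by the simple
coroots other than $\alpha^\vee$. Let $V_\eta$ be the finite-dimensional space
spanned by the operators
$$
e^\lambda\vartheta^i,\qquad \lambda\in\eta+\bZ_{\ge0}\alpha^\vee,\quad
i\in\{0,1\},\quad\alpha(\lambda)+i\le0 .
$$
We claim that there is an operator $P=\sum_\eta P_\eta$, with $P_0=1$ and
$P_\eta\in V_\eta$, such that
\begin{equation}\label{P}
\Psi_a=\Gamma(1+\nu)\,P(e^{a_\perp}E_\nu),\qquad
\Psi_{sa}=\Gamma(1-\nu)\,P(e^{a_\perp}E_{-\nu}).
\end{equation}

Let $L=\vartheta^2-4t-\nu^2$, and let $E$ be either of the two series
$e^{a_\perp}E_{\pm\nu}$. With $j=\alpha(\lambda)$, the equation $LE=0$ gives
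\begin{align*}
L(e^\lambda E)&=\big(j^2e^\lambda+2j\,e^\lambda\vartheta\big)E,\\
L(e^\lambda\vartheta E)&=\big(j^2e^\lambda\vartheta+2j\nu^2e^\lambda
+8(j+1)\,e^{\lambda+\alpha^\vee}\big)E .
\end{align*}
The last term of the first line vanishes for $j=0$, and the last term of the
second line vanishes for $j=-1$. These are the only cases in which the
inequality defining $V_\eta$ could be violated. So the two formulas define an
endomorphism $L_\eta$ of $V_\eta$, which depends on $a$ only through $\nu^2$.

On series with exponents in $a_\perp+\eta+\bC\alpha^\vee$ we have
$$
\Delta-(\alpha^\vee,\alpha^\vee)t-(a,a)=
\tfrac14(\alpha^\vee,\alpha^\vee)L+\kappa_\eta,
\qquad \kappa_\eta=2(a_\perp,\eta_\perp)+(\eta_\perp,\eta_\perp).
$$
Thus $PE$ solves (\ref{eigen}) provided that, for all $\eta\ne0$,
$$
\big(\tfrac14(\alpha^\vee,\alpha^\vee)L_\eta+\kappa_\eta\big)P_\eta
=\sum_{\alpha_i\ne\alpha}(\alpha_i^\vee,\alpha_i^\vee)\,
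e^{\alpha_i^\vee}P_{\eta-\alpha_i^\vee}.
$$
The right hand side lies in $V_\eta$, because $\alpha(\alpha_i^\vee)\le0$.
Since $\eta_\perp\ne0$, the number $\kappa_\eta$ is a nonconstant function of
$a_\perp$, so the operator on the left is invertible for very general $a$.
This defines $P$ recursively, and $P$ is the same for both choices of $E$.
The uniqueness of the solutions of (\ref{eigen}) gives (\ref{P}).

{\it Step 3.} Apply Step 2 to $a$ and to $b$, and put $\nu'=\alpha(b)=-n-\nu$.
The series
$$
\frac{\Psi_a\Psi_b}{\Gamma(1+\nu)\Gamma(1+\nu')}-
\frac{\Psi_{sa}\Psi_{sb}}{\Gamma(1-\nu)\Gamma(1-\nu')}
$$
is a sum of multiples of the series (\ref{lommel}) by
$e^{a_\perp+b_\perp+\lambda+\lambda'}$, where
$\alpha(\lambda+\lambda')+i+i'\le0$. So all its terms have level at most $-1$.
If $\alpha(\gamma)\ge n$, then $e^{a+b+\gamma}$ has non-negative level, and
its coefficient must vanish. This is the required identity, because
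$sa+sb=a+b+n\alpha^\vee$ and
$$
\frac{\Gamma(1+\nu)\Gamma(1+\nu')}{\Gamma(1-\nu')\Gamma(1-\nu)}
=\frac{\Gamma(1+\nu)}{\Gamma(1+\nu+n)}\cdot\frac{\Gamma(1+\nu')}{\Gamma(1+\nu'+n)}
=\{\nu\}_n\{\nu'\}_n .\qedhere
$$
\end{proof}

We can now prove the main result.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
Fix a point $p=uz_\sigma w^{-1}$. If $C$ is an invariant curve from $p$ to
$p'$, with tangent weight $\chi$ at $p$, then
\begin{equation}\label{class}
D_\pi|_p-D_\pi|_{p'}=(D_\pi\cdot C)\chi,\qquad
(a_p+b_p)-(a_{p'}+b_{p'})=\chi\,\gamma([C]).
\end{equation}
The first formula holds for every ray $\pi$, and the second follows from it by
(\ref{weights}). The curves through $p$ are of three types.
\begin{itemize}
\item[(I)] $C\subset Y_\sigma$. Up to exchanging $a$ and $b$, we have
$\chi=\alpha(a_p)$ with $\alpha\in\Phi^+$, and
$(a_{p'},b_{p'})=(s_\alpha a_p,b_p)$. Then $\gamma([C])=\alpha^\vee$.
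\item[(II)] $\chi=D_\rho|_p$, and the facet of $\sigma$ opposite to $v_\rho$
is shared with another maximal cone $\sigma'\in\Sigma$. Then
$C\subset u\overline Tw^{-1}$ and $p'=uz_{\sigma'}w^{-1}$. We have
$(a_{p'},b_{p'})=(a_p,b_p)$ and $\gamma([C])=0$.
\item[(III)] $\chi=D_\rho|_p$, and the facet opposite to $v_\rho$ lies in the
wall of a simple root $\alpha$, with reflection $s$. Then
$C\subset u\overline Tw^{-1}$, the point $p'$ lies in $Y_\sigma$, and
$(a_{p'},b_{p'})=(sa_p,sb_p)$. With $\epsilon=\alpha(v_\rho)>0$ we have
$\alpha(a_p+b_p)=\epsilon\chi$ and $\gamma([C])=\epsilon\alpha^\vee$.
\end{itemize}

{\it The exponents and condition (B).} For $\gamma\in Q^\vee$, let $[\gamma]$
be the vector supported on the rays of $\sigma$ with
$\sum[\gamma]_\pi v_\pi=\gamma$. For $\gamma\in Q^\vee_+$ it is a sum of
classes of curves of type (I). For $\rho\notin\sigma$, let $\delta^\rho$ be the
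linear relation which expresses $v_\rho$ through the generators of $\sigma$,
normalized by $\delta^\rho_\rho=1$. This relation is non-negative outside a
maximal cone, so it lies in the Mori cone of $\overline T$ and its image lies
in that of $X$. Every exponent in (\ref{I}) can be written uniquely as
$$d=[\gamma(d)]+\sum_{\rho\notin\sigma}d_\rho\,\delta^\rho .$$
It contributes to $I_p$ only if $\gamma(d)\in Q^\vee_+$ and $d_\rho\ge0$ for
all $\rho\notin\sigma$. So it lies in the Mori cone. Moreover, $I_p$ is
obtained from
$$
\exp\Big(\sum_{\rho\notin\sigma}q^{\delta^\rho}/\h\Big)\cdot
\sum_\gamma A_\gamma(a_p)q^{[\gamma]}\cdot\sum_\gamma A_\gamma(b_p)q^{[\gamma]}
$$
by multiplying the coefficient of $q^d$ by
$\prod_{\rho\in\sigma}\{D_\rho|_p\}_{d_\rho}$. The displayed series satisfies
(B), by Lemmas \ref{flag} and \ref{AB}. Hence so does $I_p$, by Lemma
\ref{gamma}.

{\it Condition (A).} By Lemmas \ref{flag} and \ref{AB}, the nonzero finite
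poles of $B_\gamma(a_p,b_p)$ are simple and lie among the points
$-\alpha(a_p)/k$ and $-\alpha(b_p)/k$. Those of $\{D_\rho|_p\}_{d_\rho}$ are
simple and lie among the points $-D_\rho|_p/k$. All these points are distinct,
so the poles of $I_p$ are as required.

Fix $C$ and $k$, and put $\h_0=-\chi/k$ and $\delta=k[C]$. For each ray $\pi$
we have
\begin{equation}\label{split}
\{D_\pi|_p\}_{d_\pi}=\{D_\pi|_p\}_{\delta_\pi}\,
\{D_\pi|_p+\delta_\pi\h\}_{d_\pi-\delta_\pi}.
\end{equation}
By (\ref{class}), the last factor takes at $\h_0$ the same value as
$\{D_\pi|_{p'}\}_{d_\pi-\delta_\pi}$. We compare the residue of $I_{p,d}$ at
$\h_0$ with the value of $I_{p',d-\delta}$ there.

In type (I), the pole comes from $B_{\gamma(d)}$. By condition (A) for the
flag manifold, its residue is $B_{\gamma(d)-k\alpha^\vee}(a_{p'},b_{p'})$
times the coefficient (\ref{R}) of the flag manifold. The remaining normal
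directions of $C$ in $X$ are the second flag manifold, where all degrees are
$0$, and the line bundles ${\mathcal O}(D_\pi)$, $\pi\in\sigma$. The latter
contribute the factors $\{D_\pi|_p\}_{\delta_\pi}$ of (\ref{split}) to
$R(p,C,k)$. This proves (A) in this case.

In type (II), let $\rho'$ be the ray of $\sigma'$ which is not in $\sigma$.
Then $\delta_\rho=\delta_{\rho'}=k$. The function $B_{\gamma(d)}$ is regular
at $\h_0$, and it is the same for $(p,d)$ as for $(p',d-\delta)$. The product
of the first factors in (\ref{split}) is
$$\{\chi\}_k\{0\}_k\prod_{\pi\in\sigma\cap\sigma'}\{D_\pi|_p\}_{\delta_\pi}.$$
Its residue is $R(p,C,k)$, because the weights $\alpha(a_p)$ and $\alpha(b_p)$
are the same at both ends of $C$. This proves (A) in this case.

In type (III), put $n=k\epsilon$, so that $\alpha(a_p+b_p)+n\h_0=0$. The
reflection $s$ permutes the positive roots other than $\alpha$, so the
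corresponding normal directions have degree $0$. The weight $\alpha(a_p)$
matches $\alpha(b_{p'})=\alpha(a_p)-\epsilon\chi$, and likewise with $a$ and
$b$ exchanged. Therefore
$$
R(p,C,k)=\Res_{\h_0}\Big(\{\chi\}_k\{0\}_k\{\alpha(a_p)\}_n\{\alpha(b_p)\}_n
\prod_{\pi\in\sigma,\ \pi\ne\rho}\{D_\pi|_p\}_{\delta_\pi}\Big).
$$
We have $D_\rho|_{p'}=-\chi$ and $\delta_\rho=2k$. For $\pi\ne\rho$ we use
(\ref{split}). For $\rho$ we use
$\{\chi\}_{d_\rho}=\{\chi\}_k\{\chi+k\h\}_{d_\rho-k}$, together with
$$
\{\chi+k\h\}_{d_\rho-k}=\{0\}_{d_\rho-k}=\{0\}_k\{-\chi\}_{d_\rho-2k}
\qquad\text{at }\h=\h_0 .
$$
If $d_\rho<k$, or if $d_\pi<0$ for some $\pi\notin\sigma$, then both sides of
the recursion vanish. Otherwise the recursion reduces to
$$
B_{\gamma(d)}(a_p,b_p)=\{\alpha(a_p)\}_n\{\alpha(b_p)\}_n\,
B_{\gamma(d)-n\alpha^\vee}(sa_p,sb_p)\qquad\text{at }\h=\h_0 .
$$
Since all $v_\pi$ are dominant, we have
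$$\alpha(\gamma(d))=\epsilon d_\rho+\sum_{\pi\notin\sigma}d_\pi\,\alpha(v_\pi)\ge n.$$
So the identity holds by Proposition \ref{reflection}. This completes the
proof of (A), and part (a) follows from Proposition \ref{unique}.

{\it The behaviour at infinity.} By (\ref{toda}) we have
$B_\gamma=O(\h^{-2\hgt\gamma})$. Also $\{c\}_n=O(\h^{-n})$ for $n\ge0$, and
$\{c\}_n=O(\h^{-n-1})$ for $n<0$. Let $\nu(d)$ be the number of negative
entries of $d$. By (\ref{c1}),
$$I_{p,d}=O\big(\h^{-c_1(X)\cdot d-\nu(d)}\big).$$
Suppose that $d\ne0$ contributes and $\nu(d)=0$. If $\gamma(d)\ne0$, then
$2\hgt\gamma(d)\ge2$. If $\gamma(d)=0$, then $\sum d_\rho\ge2$, since no
$v_\rho$ is zero. In both cases $c_1(X)\cdot d\ge2$. It follows that
$I=1+O(\h^{-1})$ if $-K_X$ is nef, and $I=1+O(\h^{-2})$ if $X$ is Fano. Parts
(b) and (c) now follow from the last assertion of Proposition \ref{unique}.
\qed

\section{The quantum ring of the wonderful compactification}

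Now let $G$ be adjoint and let $X$ be its wonderful compactification. The fan
has a single maximal cone, spanned by the fundamental coweights. The boundary
divisors are $D_1,\ldots,D_l$, with $D_j|_p=\alpha_j(a_p+b_p)$. The map
$\gamma$ identifies the effective curve classes with $Q^\vee_+$, so
$\Lambda=\bK[[q_1,\ldots,q_l]]$ with $q_i=q^{\alpha_i^\vee}$. Theorem
\ref{main} reads
\begin{equation}\label{wonderful}
J|_p=\sum_{\gamma\in Q^\vee_+}q^\gamma\,B_\gamma(a_p,b_p)
\prod_{j=1}^l\{\alpha_j(a_p+b_p)\}_{\alpha_j(\gamma)} .
\end{equation}

Consider the Hamiltonian of the classical Toda lattice,
$$
H(x,y)=(x,x)-\sum_i(\alpha_i^\vee,\alpha_i^\vee)\,y_i,\qquad x\in\t,\quad y\in\bC^l.
$$
In the Poisson bracket, a linear form $\lambda(x)$ acts on $y^\gamma$ by
multiplication with $\lambda(\gamma)$. There are polynomials
$R_1(x,y),\ldots,R_l(x,y)$ which Poisson commute with $H$ and are such that
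the $R_k(x,0)$ are fundamental $W$-invariants (see [Kim]).

\begin{theorem}\label{ring}
Let $\mathcal A$ be the $q$-adic completion of the $\bK[q_1,\ldots,q_l]$-algebra
generated by the coordinates of two points $x,x'\in\t$ and the inverses of the
$\alpha_j(x+x')$, subject to the relations
$$R_k(x,y)=R_k(a,0),\qquad R_k(x',y)=R_k(b,0),\qquad 1\le k\le l,$$
where
\begin{equation}\label{y}
y_i=q_i\prod_{j=1}^l\alpha_j(x+x')^{-\alpha_j(\alpha_i^\vee)} .
\end{equation}
There is an isomorphism of $\Lambda$-algebras
$(\H\otimes\Lambda,\circ)\simeq\mathcal A$ which maps $D_j$ to
$\alpha_j(x+x')$.
\end{theorem}

We first express the eigenvalues of quantum multiplication through the
$J$-function.

\begin{lemma}\label{eigenvalues}
Let $Z$ be as in section 2, and let $u_p$ be the value at $\h=0$ of
$\h\log J|_p$. There is an isomorphism of $\Lambda$-algebras
$(\H\otimes\Lambda,\circ)\simeq\prod_p\Lambda$ which maps each divisor class
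$D$ to $(D|_p+\theta_Du_p)_p$.
\end{lemma}

\begin{proof}
Use the notation of the proof of Lemma \ref{AB}, with $\tau=0$. Since
$J|_p=h\,r(1)$, the value of $\h\log h$ at $\h=0$ is $u_p$. Let $r^0$ be the
value of $r$ at $\h=0$. Equations (\ref{riccati}) give
$$r^0(D\circ\phi)=(D|_p+\theta_Du_p)\,r^0(\phi)$$
for all $\phi$. The divisor classes generate the quantum ring, so
$r^0/r^0(1)$ is a character of that ring. Modulo $\m$ it is evaluation at $p$.
Hence these characters together define an isomorphism.
\end{proof}

\noindent{\it Proof of Theorem \ref{ring}.}
Fix $p$. Let $u(y)$ be the value at $\h=0$ of
$\h\log\sum A_\gamma(a_p)y^\gamma$, and put $x(y)=a_p+\nabla u(y)$. Lemma
\ref{eigenvalues} for the flag manifold, together with (\ref{two}), gives
$H(x(y),y)=(a,a)$.

We show that the other conservation laws follow, as in [Kim]. The graph of
$x(y)$ is Lagrangian and $H$ is constant on it, so the Hamiltonian vector
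field of $H$ is tangent to it. Therefore $R_k(x(y),y)$ is annihilated by the
derivation $y^\gamma\mapsto(x(y),\gamma)y^\gamma$. A nonconstant term
$cy^\gamma$ of lowest degree would satisfy $(a_p,\gamma)c=0$, which forces
$c=0$. Hence
$$R_k(x(y),y)=R_k(a_p,0)=R_k(a,0).$$
In the same way we obtain $x'(y)=b_p+\nabla u'(y)$ with
$R_k(x'(y),y)=R_k(b,0)$.

By (\ref{wonderful}), the series $J|_p$ arises from the product of the two
Toda series by $l$ applications of Lemma \ref{gamma}, with
$c=\alpha_j(a_p+b_p)$ and $\ell=\alpha_j$. Put $\xi=a_p+b_p+\nabla u_p(q)$.
The second assertion of that lemma gives
$$
\xi=x(y)+x'(y),\qquad\text{where}\quad
y^\gamma=q^\gamma\prod_j\alpha_j(\xi)^{-\alpha_j(\gamma)} .
$$
Thus $(x(y),x'(y))$ is a solution over $\Lambda$ of the equations which define
$\mathcal A$, and it reduces to $(a_p,b_p)$ modulo $\m$. By Lemma
\ref{eigenvalues}, the component of $D_j$ at $p$ is
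$\alpha_j(\xi)=\alpha_j(x(y)+x'(y))$.

Modulo $\m$, the equations become $R_k(x,0)=R_k(a,0)$ and
$R_k(x',0)=R_k(b,0)$. They have exactly $|W|^2$ solutions, namely the points
$(a_p,b_p)$. All of them are simple, and no $\alpha_j(a_p+b_p)$ vanishes. By
Hensel's lemma, evaluation at the $|W|^2$ solutions found above is an
isomorphism $\mathcal A\simeq\prod_p\Lambda$. Composing it with the inverse of
the isomorphism of Lemma \ref{eigenvalues} proves the theorem. \qed

\medskip
For $G=PGL_2$, put $\nu=\alpha(a)$ and $\nu'=\alpha(b)$. The relations are
$\alpha(x)^2-4y=\nu^2$ and $\alpha(x')^2-4y=\nu'^2$, with $y=q/D^2$ and
$D=\alpha(x+x')$. Eliminating $x$ and $x'$ gives
$$\prod_{\pm,\pm}(D\pm\nu\pm\nu')=16q.$$
This is the equivariant quantum relation of $\bP^3$, in which the boundary
quadric $D$ is twice the hyperplane class.

\end{document}
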